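\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\tp}{\mathrm{top}}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\cH}{\mathcal H}
\newcommand{\bT}{\overline T}\newcommand{\ep}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{Simplicity of trivial zeros of $p$-adic $L$-functions at near central points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Benois expressed the derivative of the $p$-adic $L$-function of a modular form at a near central trivial zero in terms of a global $\ell$-invariant. We prove that this invariant is non-zero, and hence that the zero is simple, for $100\%$ of the twists of any fixed $p$-power order, under a mild condition on the residual representation. In weight three we prove the same without twisting, for all but finitely many $p$.
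\end{abstract}
\maketitle

\section*{\S0. Introduction}

\hd{0.1. Trivial zeros of modular forms.}
The aim of this paper is to show that a trivial zero of a modular form at a near central point is almost always simple. Let $f$ be a newform of level $N$, character $\ep$ and odd weight $k\geqslant3$. Fix an odd prime $p$ and an embedding $\overline\Q\subset\overline\Q_p$, and put $k_0=(k+1)/2$ and $\alpha=p^{k_0-1}$. We call the pair $(f,p)$ \emph{exceptional} if $\alpha$ is a root of $X^2-a_pX+\ep(p)p^{k-1}$. This covers both the crystalline case $p\nmid N$ and the potentially crystalline case $p\mid N$.

For such a pair the $p$-adic $L$-function $L_p(f,s)=L_{p,\alpha}(f,\omega^{k_0},s)$ vanishes at $s=k_0$ \cite{MTT}, although the algebraic part $\widetilde L(f,k_0)$ of the complex $L$-value is non-zero \cite{JS}. The main theorem of Benois \cite{Ben2} states that
\[
L_p'(f,k_0)=\ell_\alpha(f)\Big(1-\frac{\ep(p)}p\Big)\widetilde L(f,k_0),\tag{1}
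\]
where $\ell_\alpha(f)$ is the invariant constructed in \cite{Ben1}. Thus the zero has the expected order, namely one, exactly when $\ell_\alpha(f)\ne0$. If $\ell_\alpha(f)=0$, then (1) says nothing about the complex $L$-value.

\hd{0.2. Non-vanishing of $\ell$-invariants.}
The analogous non-vanishing is known for Dirichlet characters \cite{FG} and for elliptic curves over $\Q$ with split multiplicative reduction \cite{BDGP}. Both proofs rest on transcendence theorems. At a near central point, $\ell_\alpha(f)$ measures the position of a global Galois cohomology class inside a local cohomology group, and no such theorem is available. Derivative formulas have since been proved in other settings, for instance for Hilbert modular forms at the central point \cite{BDJ} and for Rankin--Selberg convolutions at near central points \cite{BH}. In the latter case, too, non-vanishing is left as an expectation.

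\hd{0.3. The main results.}
If $\eta$ is a primitive Dirichlet character with $\eta(p)=1$, then $(f\otimes\eta,p)$ is again exceptional. We order characters by conductor. Consider the following condition on the residual representation $\overline\rho_f$.

\smallskip\noindent
{\bf (H)} There is $\sigma\in G_{\Q(\mu_p)}$ such that neither of the eigenvalues $\xi_1,\xi_2$ of $\overline\rho_f(\sigma)$ is conjugate over $\F_p$ to one of $1,\ \xi_1/\xi_2,\ \xi_2/\xi_1$.

\smallskip\noindent
By Lemma 4.2.2 it holds in each of the following cases:

$\bullet$ $p\nmid N$ and $p+1\nmid 3(k-1)$;

$\bullet$ $\overline\rho_f(G_{\Q(\mu_p)})$ contains a scalar other than $1$.

\begin{stm}{Theorem A}
Let $(f,p)$ be an exceptional pair satisfying {\bf (H)} and let $n\geqslant1$. For $100\%$ of the characters $\eta$ of order $p^n$ with $\eta(p)=1$ one has
\[
\ell_\alpha(f\otimes\eta)\neq0\qquad\text{and}\qquad \mathrm{ord}_{s=k_0}L_p(f\otimes\eta,s)=1 .
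\]
More precisely, for every $\kappa>0$ there is a constant $C$ such that, for every $\ell_0\in\overline\Q_p$, the set of these $\eta$ with
\[
v_p\big(\ell_\alpha(f\otimes\eta)-\ell_0\big)>C\qquad\text{or}\qquad v_p\big(\ell_\alpha(f\otimes\eta)\big)<-C
\]
has upper density less than $\kappa$.
\end{stm}

\begin{stm}{Theorem B}
Let $f$ have weight $3$, and choose its periods so that its modular symbols are algebraic integers. If $(f,p)$ is exceptional and $p\nmid N$, then
\[
v_p\big(\ell_\alpha(f)+1\big)\geqslant 1-v_p\big(\widetilde L(f,2)\big).
\]
In particular, $\ell_\alpha(f)\ne0$ and the trivial zero is simple for all but finitely many $p$.
\end{stm}

\noindent{\bf Remarks.}
1) Condition {\bf (H)} always holds after one quadratic twist. Hence \emph{every} exceptional pair has infinitely many twists with a simple trivial zero (Corollaries 4.4.1).

2) All the forms $f\otimes\eta$ in Theorem A have the same Galois representation at $p$. So the theorem shows that $\ell_\alpha(f)$, unlike the Fontaine--Mazur invariant at the central point, is not determined by the local representation.

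3) One expects that $\ell_\alpha(f)\neq0$ for every exceptional pair. We do not prove this. For $k\geqslant5$ our result is statistical, and the method does not apply to families of twists of order prime to $p$.

4) The proof of Theorem A follows the strategy introduced by Smith \cite{Sm1,Sm2} for Selmer groups in twist families. From him we take the decomposition of the family into product sets, the use of higher differences of twists, and the reduction of such a difference to a symbol attached to two primes. His distribution theorem \cite[Theorem 2.14]{Sm2} concerns twists which are totally ramified at each new prime, and it excludes residual modules with extra automorphisms, such as those coming from a large coefficient field. We therefore give a direct argument, which avoids computing the distribution of the residual Selmer groups. Congruences between twists of $p$-power order were also used by Kriz and Nordentoft \cite{KN} to prove non-vanishing of complex $L$-values.

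\hd{0.4. The plan of the paper.}
In \S1 we collect facts from Galois cohomology and analytic number theory. In \S2 we state a theorem on the localisation at $p$ of the cohomology of twists of a general $p$-adic representation, and we describe this cohomology by a matrix over a group ring. The theorem is proved in \S3. In \S4 we deduce Theorem A and prove Theorem B. The proof of Theorem B is independent of \S\S1--3.

\section*{\S1. Preliminaries}

\hd{1.1. Galois cohomology} (see \cite{NSW}).
We write $G_v$ for a decomposition group at $v$. For a finite set of primes $\Sigma\ni p$, let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup\{\infty\}$. For a finite $p$-primary $G_\Sigma$-module $M$ put $M^\vee=\Hom(M,\mu_{p^\infty})$. We use two parts of Poitou--Tate duality.

\smallskip
(PT1) The images of $H^1(G_\Sigma,M)$ in $\bigoplus_{v\in\Sigma}H^1(G_v,M)$ and of $H^1(G_\Sigma,M^\vee)$ in $\bigoplus_{v\in\Sigma}H^1(G_v,M^\vee)$ are exact annihilators for the sum of the local pairings $\langle\ ,\ \rangle_v$.

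(PT2) If localisation at $\Sigma$ is injective on $H^1(G_\Sigma,M^\vee)$, then it is injective on $H^2(G_\Sigma,M)$.
\smallskip

Fix a generator $\zeta_p$ of $\mu_p$ and use it to identify $\mu_p$ with $\F_p$. A \emph{marking} of a prime $q\equiv1\pmod p$ is a choice of $G_q$, of an arithmetic Frobenius $\Fr_q\in G_q$, and of an inertia element $\tau_q\in G_q$ which multiplies $q^{1/p}$ by $\zeta_p$. Suppose that inertia at $q$ acts on $M$ through a $p$-group. By the tame relation, $c\mapsto(x,y)=(c(\Fr_q),c(\tau_q))$ identifies $Z^1(G_q,M)$ with the set of solutions of
\[
(\tau_q^q-1)\,x=(\Fr_q-1-\tau_q-\dots-\tau_q^{q-1})\,y.\tag{2}
\]
If $M$ is unramified at $q$ and $pM=0$, then (2) says that $y$ is fixed by $\Fr_q$. If moreover one of the classes $c,c^*$ is unramified, then, with a suitable choice of the common sign of all local pairings,
\[
\langle c,c^*\rangle_q=\langle c(\Fr_q),c^*(\tau_q)\rangle-\langle c(\tau_q),c^*(\Fr_q)\rangle.\tag{3}
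\]

\hd{1.2. The Chebotarev theorem.}
Fix a finite Galois extension $K\neq\Q$ of $\Q$. We consider Galois extensions $K'/\Q$ containing $K$ such that $[K':K]$ is a bounded power of $p$. For these, $\log|\mathrm{disc}\,K'|\ll\sum\log q$, the sum being over the ramified primes \cite[Proposition 6]{Se}.

\begin{stm}{Lemma 1.2.1}
There is $c>0$ with the following property. Let $0<\delta\leqslant1$ and suppose that $u=\min\big(\log x/\log|\mathrm{disc}\,K'|,\sqrt{\log x}\big)\geqslant1/c$. Then the number of primes in $(x,xe^\delta]$ whose Frobenius lies in a given conjugacy class $\mathcal C$ of $\Gal(K'/\Q)$ is
\[
\frac{|\mathcal C|}{[K':\Q]}\int_x^{xe^\delta}\frac{dt}{\log t}\ \big(1+O(\delta^{-1}e^{-cu})\big).
\]
\end{stm}
\begin{proof}
This follows from \cite[Theorem 1.1]{TZ}, once we bound the term $\mathrm{Li}(x^\beta)$ coming from a possible exceptional zero $\beta$ of $\zeta_{K'}$. By \cite[Theorem 3]{St}, $\beta$ is a zero of the zeta function of a quadratic subfield of $K'$. Since $p$ is odd, this subfield lies in $K$. So $\beta$ is bounded away from $1$.
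\end{proof}

\hd{1.3. Counting characters.}
Fix $n\geqslant1$ and a root of unity $\zeta\in\overline\Q_p$ of order $p^n$. Put $E=\Q_p(\zeta)$, $O=\Z_p[\zeta]$ and $\la=\zeta-1$. Let $\cY$ be the group of characters $G_\Q\to\langle\zeta\rangle$ unramified at $p$, and $\cY(X)$ the set of those of conductor at most $X$. Each of them is a product of characters of distinct prime conductors $q\equiv1\pmod p$. The number $\gcd(p^n,q-1)-1$ of characters of conductor $q$ has mean value $n$ over the primes. Hence $\#\cY(X)\asymp X(\log X)^{n-1}$ by \cite{Wi}.

The characters with $\eta(p)=1$ form a subgroup of finite index, and those of order less than $p^n$ have density zero. So the characters considered in Theorem A have positive lower density in $\cY$.

Let $\mathcal A\subset\cY(X)$ be a set of characters of prime conductor. Let $\mu(\mathcal A)$ be the sum of the reciprocals of their conductors, and $\omega_{\mathcal A}(\eta)$ the number of factors of $\eta$ lying in $\mathcal A$. The upper bound for sums of non-negative multiplicative functions \cite[Theorem 01]{HT} gives, uniformly in $\mathcal A$,
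\[
\sum_{\eta\in\cY(X)}z^{\omega_{\mathcal A}(\eta)}\ll\#\cY(X)\,e^{(z-1)\mu(\mathcal A)},\qquad z\in\{1/2,\,2\}.\tag{4}
\]

\hd{1.4. The box inequality.}
Let $F$ be a complex function on a product of $l$ finite sets. Let $u_1,\dots,u_l$ be functions bounded by $1$ such that $u_i$ does not depend on the $i$-th variable. Applying Cauchy--Schwarz $l$ times gives
\[
\big|\Ex\,F u_1\cdots u_l\big|^{2^l}\leqslant\Ex_{x,x'}\prod_{I\subset\{1,\dots,l\}}F^{I}(x_I).\tag{5}
\]
Here $x_I$ has coordinates $x'_i$ for $i\in I$ and $x_i$ otherwise, and $F^I$ is $F$ or $\overline F$ according as $|I|$ is even or odd.

\section*{\S2. Localisation at $p$ in families of twists}

\hd{2.1. The statement.}
Let $V$ be an irreducible $E$-linear representation of $G_\Q$ of dimension $d$, unramified outside a finite set $S_0\ni p$. Let $\cH$ be the image of $G_{\Q(\mu_{p^n})}$ in $\mathrm{GL}(V)$. For a stable $O$-lattice $T$ put $\bT=T/\la T$. We assume the following conditions, which do not depend on $T$.

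\smallskip
{\bf 1)} Some element of $\cH$ has no non-zero fixed vector in $\bT$.

{\bf 2)} $H^1(\cH,B)=0$ for every Jordan--H\"older factor $B$ of the $\F_p[\cH]$-modules $\bT$ and $\bT^\vee$.
\smallskip

Write $H^1_{f,\{p\}}$ for the group of global classes unramified at all primes other than $p$. For $\eta\in\cY$ with $\eta(p)=1$ put
\[
W(\eta)=\mathrm{Im}\big(H^1_{f,\{p\}}(\Q,V\otimes\eta)\longrightarrow H^1(\Q_p,V)\big).
\]

\begin{stm}{Theorem 2.1.1}
Let $W$ be a non-zero proper subspace of $H^1(\Q_p,V)$ and let $\kappa>0$. Then $W$ has a neighbourhood $\mathcal U$ in the Grassmannian such that the set of $\eta$ with $\eta(p)=1$ and $W(\eta)\in\mathcal U$ has upper density less than $\kappa$ in $\cY$.
\end{stm}

\hd{2.2. Coordinates on global cohomology.}
Let $T_0$ be a stable lattice. By irreducibility and compactness, there is $i$ such that the $O[G_\Q]$-span of any vector of $T_0-\la T_0$ contains $\la^iT_0$. So the stable lattices fall into finitely many homothety classes. Let $\mathcal T$ be a set of representatives. A \emph{residual module} will mean a $G_\Q$-subquotient of $\bT$ or $\bT^\vee$ for some $T\in\mathcal T$.

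For $m\geqslant0$ let $K_m$ be the field cut out by $\mu_{p^n}$ and the modules $T/p\la^mT$, $T\in\mathcal T$. By {\bf 1)}, {\bf 2)} and inflation--restriction,
\[
H^1(\Q,B)\longrightarrow\Hom(G_{K_m},B)\quad\text{is injective for every residual module }B.\tag{6}
\]
Choose $\sigma_0\in G_{\Q(\mu_{p^n})}$ as in {\bf 1)} and replace it by its prime-to-$p$ part. Then $\eta(\sigma_0)=1$ for all $\eta\in\cY$, and $\sigma_0-1$ is invertible on all coefficient modules below. So these modules have no global invariants, and each global class contains exactly one cocycle vanishing at $\sigma_0$. \emph{We identify the class with this cocycle.}

By (6) we can choose a finite set $S_1$ of primes outside $S_0$, split in $K_0$, such that localisation at $S_1$ is injective on $H^1(G_{S_0},B)$ for every residual module $B$. Put $S=S_0\cup S_1$. A class which is trivial at $S_1$ is unramified there, so
\[
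H^1(G_S,B)\longrightarrow\bigoplus_{v\in S_1}\Hom(G_v,B)\quad\text{is injective.}\tag{7}
\]
For each $v\in S$ fix finitely many topological generators of $G_v$, say $d_v$ of them.

Now fix $T\in\mathcal T$ and put $h=\dim H^1(G_S,\bT)$. By (7) there are elements $\gamma_i\in\bigcup_{v\in S_1}G_v$ and linear forms $u_i:T\to O$ such that
\[
z(c)=\big(u_i(c(\gamma_i))\big)_{1\leqslant i\leqslant h}
\]
defines an isomorphism $H^1(G_S,\bT)\simeq\F_p^h$. The choices made so far do not depend on the integer $m\geqslant3$, which we fix next.

Let $Q$ be a finite set of marked primes $q\equiv1\pmod p$ outside $S$, and put $G=G_{S\cup Q}$. Let $\Delta$ be the largest abelian quotient of $G$ which is killed by $p^n$ and unramified at $p$. The ring $\Lambda=(O/\la^m)[\Delta]$ is local and self-injective. For a finite $\Lambda$-module $M$, the group $G$ acts diagonally on $T\otimes_OM$.

Borrowing a term of Mazur and Rubin \cite{MR}, we call $q\in Q$ \emph{silent} if $\Fr_q$ has no non-zero fixed vector in $\bT$. At a silent prime all local cohomology groups of $T\otimes M$ and of the residual modules vanish. Let $R$ be the set of the other primes in $Q$. For $r\in R$ we use $\Fr_r,\tau_r$ as generators and put $d_r=2$. Thus for $v\in S\cup R$ we regard $Z^1(G_v,T\otimes M)$ as a submodule of $(T\otimes M)^{d_v}$.

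Put $P(M)=(T\otimes M)^R\oplus M^h$ and consider the map
\[
\mathbf y:H^1(G,T\otimes M)\longrightarrow P(M),\qquad \mathbf y(c)=\big((c(\tau_r))_{r\in R},\ z(c)\big).
\]
For $M=\F_p$ it is injective. Its image is $\bigoplus_r\bT^{\,\Fr_r=1}\oplus\F_p^h$, by (PT1) and by (7) for $\bT^\vee$. By induction on the length, $\mathbf y$ is injective for every $M$.

Since $\Lambda$ is self-injective, restriction of cocycles to $G_v$ extends from $H^1(G,T\otimes\Lambda)$ to a $\Lambda$-linear map
\[
A_v:P(\Lambda)\longrightarrow(T\otimes\Lambda)^{d_v},\qquad v\in S\cup R.
\]
For $r\in R$ we take it of the form $A_r(y)=(x_r(y),y_r)$. The $A_v$ are matrices over $\Lambda$, so they act on every $P(M)$. Embedding $M$ in a free module shows that $A_v\mathbf y(c)=c|_{G_v}$ for all $M$ and $c$.

\begin{stm}{Lemma 2.2.1}
Let $y\in P(M)$ be such that $A_ry$ is a cocycle for all $r\in R$. Assume that for each $v\in S$, either $A_vy$ is a cocycle, or $\la M=0$ and $G_v$ acts trivially on $M$. Then $y=\mathbf y(c)$ for some $c$.
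\end{stm}
\begin{proof}
We use induction on the length of $M$. Let $M_0\simeq\F_p$ be a submodule. The image of $y$ in $P(M/M_0)$ is $\mathbf y(\overline c)$ for some $\overline c$. By assumption, $\overline c|_{G_v}$ lifts to $T\otimes M$ for all $v\in S\cup R$. Hence the obstruction in $H^2(G,\bT)$ to lifting $\overline c$ is locally trivial, and it vanishes by (PT2) and (7). Let $c$ be a lift. Then $y-\mathbf y(c)$ lies in $P(M_0)$, and by (2) its component at $r$ is fixed by $\Fr_r$. So it lies in the image of $\mathbf y$.
\end{proof}

\hd{2.3. The matrix of a twist.}
Let $\eta\in\cY$ be a character of $\Delta$. Let $Q(\eta)\subset Q$ and $R(\eta)\subset R$ be the subsets where $\eta$ ramifies, and put $\Sigma(\eta)=S\cup R(\eta)$. Specialise the $A_v$ by $\eta:\Lambda\to O/\la^m$, and delete the rows and columns attached to $R-R(\eta)$. This gives a matrix
\[
A(\eta):\ (T^{R(\eta)}\oplus O^h)/\la^m\longrightarrow\bigoplus_{v\in\Sigma(\eta)}(T/\la^m)^{d_v}.
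\]
Each entry is the value at $\eta$ of an element of $\Lambda$ which depends only on its row and column.

Let $\cZ_v\subset T^{d_v}$ be the module of cocycles $G_v\to T\otimes\eta$ whose class in $H^1(\Q_v,V\otimes\eta)$ is unramified if $v\ne p$, and lies in $W$ if $v=p$. When $\eta(p)\ne1$ we impose no condition at $p$. Each $\cZ_v$ is a direct summand containing the coboundaries. For $r\in R(\eta)$ and $t=\eta(\tau_r)$ one has $H^1(\Q_r,V\otimes\eta)=0$, and (2) gives
\[
\cZ_r=\{(x,y)\ :\ (t-1)x=(\eta(\Fr_r)\Fr_r-1)y\}.
\]
This module has rank $d$. Since $t-1$ divides $p$, its reduction modulo $\la^m$ depends only on $t$, on $\eta(\Fr_r)$ and on the image of $\Fr_r$ in $\Gal(K_m/\Q)$.

We call $r$ a \emph{test prime} if it splits in $K_m$ and $t$ has order $p^n$. In that case
\[
\cZ_r/\la=\{(x,y)\ :\ x=\beta_ry\}\quad\text{for some scalar }\beta_r\in\F_p.\tag{8}
\]

For $1\leqslant j\leqslant m$ we define two $\F_p$-vector spaces.

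$\bullet$ $\Sel_j$ consists of the reductions modulo $\la$ of the vectors $\tilde y$ with $A(\eta)\tilde y\in\bigoplus\cZ_v$ modulo $\la^j$.

$\bullet$ $\Sel_j^*$ consists of the reductions modulo $\la$ of the linear forms $\tilde w$ on the target of $A(\eta)$ which kill $\bigoplus\cZ_v$ and satisfy $\tilde wA(\eta)\equiv0\pmod{\la^j}$.

\noindent Both sequences decrease with $j$. Counting rows and columns gives
\[
\dim\Sel_1\leqslant\dim\Sel_1^*+h.\tag{9}
\]
For $j<m$ the formula
\[
\langle y,w\rangle_j=\la^{-j}\,\tilde wA(\eta)\tilde y\ \bmod\la
\]
defines a bilinear pairing on $\Sel_j\times\Sel^*_j$. It does not depend on the lifts, and it vanishes if $y\in\Sel_{j+1}$.

For a linear form $w=(w_v)$ over $\F_p$ and $r\in R(\eta)$ write $w_r=(w'_r,w''_r)$, where $w'_r\in\bT^\vee$ pairs with $x$ and $w''_r$ pairs with $y$. If $y\in\Sel_1$ and $w\in\Sel_1^*$, then $y_r$ and $w'_r$ are fixed by $\Fr_r$. This follows from (2) for $y_r$, and for $w_r'$ from the fact that $w$ kills coboundaries.

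\begin{stm}{Lemma 2.3.1}
i) For each $w\in\Sel^*_1$ there is a unique $c_w\in H^1(G_{S\cup Q(\eta)},\bT^\vee)$ such that $w_v$ restricts to $\langle\,\cdot\,,c_w\rangle_v$ on $Z^1(G_v,\bT)$ for all $v\in\Sigma(\eta)$. It is unramified at $r\in R(\eta)$ if and only if $w'_r=0$. If $r$ is a test prime and $w'_r=0$, then $w_r=0$ and $c_w$ is trivial at $r$.

ii) At most $C_0=\prod_{v\in S}p^{d\,d_v}$ elements $w\in\Sel_1^*$ satisfy $c_w=0$.

iii) If $c^*\in H^1(G_{S\cup Q(\eta)},(T\otimes\eta)^*(1))$ is orthogonal to $\cZ_v$ for all $v\in\Sigma(\eta)$, then $c^*\bmod\la$ equals $c_w$ for some $w\in\Sel^*_m$.
\end{stm}
\begin{proof}
i) The form $w$ kills local coboundaries and restrictions of global cocycles. So $c_w$ exists by (PT1), and it is unique by (7). The other assertions follow from (3) and (8).

ii) If $c_w=0$, then all $w'_r$ vanish. The equation $wA(\eta)=0$ then determines the $w''_r$ in terms of $(w_v)_{v\in S}$.

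iii) Consider the form $\sum_v\langle\,\cdot\,,c^*\rangle_v$ on $\bigoplus_{v\in\Sigma(\eta)} Z^1(G_v,T\otimes\eta/\la^m)$. At a prime of $R-R(\eta)$, equation (2) holds automatically when $y=0$. So by Lemma 2.2.1, an element of this direct sum which lies in the image of $A(\eta)$ comes from a global class unramified outside $S\cup Q(\eta)$. The form kills such an element by reciprocity. Extend the form by zero on the image of $A(\eta)$, and then to the whole target, using that $O/\la^m$ is self-injective. Its reduction is the required $w$.
\end{proof}

\hd{2.4. Differences.}
Let $\chi_1,\dots,\chi_j\in\cY$ be characters of $\Delta$, and write $\chi_i\equiv1+\la\overline\chi_i\pmod{\la^2}$ with $\overline\chi_i:\Delta\to\F_p$. For $\varphi=\sum\varphi_g[g]\in\Lambda$ one has
\[
\sum_{I\subset\{1,\dots,j\}}(-1)^{j-|I|}\varphi\Big(\eta\prod_{i\in I}\chi_i\Big)=\sum_g\varphi_g\,\eta(g)\prod_{i=1}^j(\chi_i(g)-1).\tag{10}
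\]
Make $D=\F_p[e_1,\dots,e_j]/(e_1^2,\dots,e_j^2)$ a $\Lambda$-algebra by $g\mapsto\prod(1+\overline\chi_i(g)e_i)$. Let $\tp:D\to\F_p$ be the coefficient of $e_1\cdots e_j$. Then (10) is divisible by $\la^j$, and for $j<m$ it is congruent to $\la^j\,\tp(\varphi)$ modulo $\la^{j+1}$, whatever $\eta$ is.

Put $M=\bT\otimes D$. By means of $\tp$ we identify $M^\vee$ with $\bT^\vee\otimes D$, where $g$ now acts on $D$ by $\prod(1-\overline\chi_i(g)e_i)$. For $u\in\bT$ let $[u]_r\in P(D)$ be the vector whose only non-zero component is $u\otimes1$ at $r$.

\begin{stm}{Proposition 2.4.1}
Let $j\geqslant0$ and let $q_1,q_1',\dots,q_j,q'_j$ be distinct silent primes. Assume that $\chi_i$ has conductor $q_iq_i'$ and that $\chi_i(\tau_{q_i})$ has order $p^n$. Let $r\neq r'$ be primes in $R$, and assume that all $\chi_i$ are trivial on $G_v$ for $v\in S\cup\{r,r'\}$. Let $y_1,y_2\in\bT$ and $w_1,w_2\in\bT^\vee$, with $y_1$ and $w_1$ fixed by $\Fr_r$ and $\Fr_{r'}$. Put $\Sigma=S\cup\{q_1,q_1',\dots,q_j,q_j',r,r'\}$.

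Then there are $c\in H^1(G_\Sigma,M)$ and $c^*\in H^1(G_\Sigma,M^\vee)$, independent of the markings outside $\Sigma$, such that the function
\[
\Phi(g)=\tp\big(\langle c(g),w_2\rangle+\langle y_2,c^*(g)\rangle\big)
\]
has the following properties.

i) If $s\in R-\Sigma$, all $\chi_i$ are trivial on $G_s$, and $\Fr_s$ fixes $y_2$, then
\[
\Phi(\Fr_s)=\tp\Big(\big\langle x_s([y_1]_r-[y_1]_{r'}),w_2\big\rangle+\big\langle(x_r-x_{r'})([y_2]_s),w_1\big\rangle\Big).
\]

ii) If $g\mapsto\langle gy_1,w_2\rangle+(-1)^j\langle y_2,gw_1\rangle$ is not the zero function, then $\Phi$ is non-zero on some conjugate of $\tau_r$.
\end{stm}
\begin{proof}
By Lemma 2.2.1 there is a class $c$ with $\mathbf y(c)=[y_1]_r-[y_1]_{r'}$. It accounts for the first term in i).

To construct $c^*$, consider the linear form
\[
l(c')=\tp\langle c'(\Fr_r)-c'(\Fr_{r'}),w_1\rangle .
\]
The map $z$ is injective on $H=H^1(G_{\Sigma-\{r,r'\}},M)$, because $\mathbf y$ is injective. So $l=l_0\circ z$ on $H$ for some linear form $l_0$. Since $G_v$ acts trivially on $M$ for $v\in S_1$, the expression $l-l_0\circ z$ defines a linear form on
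\[
\bigoplus_{v\in\Sigma-\{r,r'\}}H^1(G_v,M)\ \oplus\ H^1_{\rm ur}(G_r,M)\oplus H^1_{\rm ur}(G_{r'},M).
\]
It kills the global classes in this space. By (PT1) it is therefore the pairing with some $c^*\in H^1(G_\Sigma,M^\vee)$, and (3) gives $c^*(\tau_r)=w_1\otimes1$.

Let $s$ be as in i). By Lemma 2.2.1 there is a class $c'$ with $\mathbf y(c')=[y_2]_s$. It is unramified at $r$ and $r'$, and $z(c')=0$. Reciprocity and (3) give
\[
l(c')=\sum_{v\in\Sigma}\langle c',c^*\rangle_v=-\langle c',c^*\rangle_s=\tp\langle y_2,c^*(\Fr_s)\rangle .
\]
This proves i).

Since $\tau_r$ acts trivially on $M$ and $M^\vee$, we have
\[
\Phi(g\tau_rg^{-1})=\overline\chi_1(g)\cdots\overline\chi_j(g)\,\big(\langle gy_1,w_2\rangle+(-1)^j\langle y_2,gw_1\rangle\big).
\]
Multiplying $g$ by inertia elements at the $q_i$, we can make every $\overline\chi_i(g)$ equal to $1$ without changing the last factor. This proves ii).
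\end{proof}

\section*{\S3. Proof of Theorem 2.1.1}

In this section $m$ is fixed, $K=K_m$, $X\to\infty$ and $Y=\sqrt{\log\log X}$. Constants may depend on $m$ unless the contrary is stated. A quantity is \emph{negligible} if it is $O(\exp(-ce^{Y/2}))$ for some $c>0$. This property is preserved by taking fixed roots and by multiplying by $\exp(O(Y^4))$.

\hd{3.1. Boxes.}
\hd{3.1.1. Typical boxes.}
Put $\delta=Y^{-3}$ and cut $(\exp(e^Y),\infty)$ into intervals $(x,xe^\delta]$. The \emph{height} of such an interval, and of the primes in it, is $Y^{-1}\log\log x$. Smaller primes have height $0$. Fix a representative of each conjugacy class of $\Gal(K/\Q)$.

A \emph{slot} $a$ consists of one of these intervals, a representative $\sigma_a$, and an element $t_a\neq1$ of $\langle\zeta\rangle$. Let $\mathcal P_a$ be the set of primes in the interval with Frobenius class $\sigma_a$. We require the order of $t_a$ to divide $q-1$ for $q\in\mathcal P_a$, which is a condition on $\sigma_a$. We write $\mathrm{ht}(a)$ for the height of the interval.

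A \emph{box} consists of a character $\eta_0\in\cY$ ramified only at primes of height $0$, together with a finite set of slots with distinct intervals. Once the primes are marked, a point $(q_a)\in\prod\mathcal P_a$ gives the character
\[
\eta=\eta_0\prod_a\eta_a,\qquad \mathrm{cond}(\eta_a)=q_a,\quad\eta_a(\tau_{q_a})=t_a .
\]
For any markings, the boxes partition the set of characters having no two ramified primes in the same interval. The remaining characters have density zero, since their proportion in $\cY(X)$ is
\[
\ll\sum_{\exp(e^Y)<q<q'<2q}\frac1{qq'}=o(1).
\]
We consider only boxes which meet $\cY(X)$. Such a box is \emph{typical} if the following conditions hold.

\smallskip
(B1) For each integer $i\geqslant0$, its characters have at most $C_1Y$ ramified primes of height in $[i,i+1)$.

(B2) It has at least $m$ slots of height in $[1,2)$ whose primes are silent and for which $t_a$ has order $p^n$.

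(B3) It has at least $c_1Y^2$ slots of height $\geqslant5$ with $\sigma_a=1$ and $t_a$ of order $p^n$. We call all such slots \emph{test slots}.
\smallskip

For the sets $\mathcal A$ corresponding to these three conditions one has $\mu(\mathcal A)\leqslant nY+O(1)$, $\mu(\mathcal A)\asymp Y$ and $\mu(\mathcal A)\asymp Y^2$ respectively. For (B2) this uses the class of $\sigma_0$. Apply (4) with $z=2$ in the first case and with $z=1/2$ in the others. For suitable $C_1,c_1>0$ we find that all but $o(\#\cY(X))$ elements of $\cY(X)$ lie in typical boxes. A typical box has $O(Y^2)$ slots, so it is contained in $\cY(2X)$.

\hd{3.1.2. Random markings.}
Let $Q$ be the set of primes $q\leqslant2X$ outside $S$ with $q\equiv1\pmod p$. We mark them independently at random. Namely, we choose $G_q$ according to Haar measure, subject to the condition that its Frobenius in $\Gal(K/\Q)$ is the fixed representative, and then we choose $\Fr_q$ and $\tau_q$ uniformly. The matrices $A_v$ can be chosen to depend only on the images of the markings in a finite quotient of $G$.

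Fix a typical box and choose a point of it uniformly, independently of the markings. Probabilities and expectations refer to both choices, and all estimates are uniform in the box. By Lemma 1.2.1, $1/|\mathcal P_a|$ is negligible. The same lemma shows that, for $K'$ as in 1.2,
\[
\begin{gathered}
\text{if }\log\log|\mathrm{disc}\,K'|\leqslant(\mathrm{ht}(a)-\tfrac12)Y,\text{ then }\Fr_{q_a}\text{ is uniformly distributed}\\
\text{on the fibre of }\Gal(K'/\Q)\text{ above }\sigma_a,\text{ up to a negligible error.}
\end{gathered}\tag{11}
\]

Two slots are \emph{distant} if their heights differ by at least $1$. A slot is \emph{active} if its height is at least $3$ and its primes are not silent. The primes of $R(\eta)$ which do not belong to active slots are called \emph{inactive}. There are $O(Y)$ of them.

Indexing rows and columns by slots rather than by primes, we regard all the matrices $A(\eta)$ of the box as having the same shape. The \emph{symbols} of $\eta$ are the values of $\eta_0$ and of the $\eta_a$ on the chosen generators of $G_v$, $v\in\Sigma(\eta)$. There are $O(Y^4)$ symbols, and they determine all the modules $\cZ_v/\la^m$. For fixed markings, each symbol depends on at most two of the primes $q_a$.

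\hd{3.2. An exponential sum.}
Let $y$ be a vector in the source of $A(\eta)$ modulo $\la$, and let $w$ be a linear form on its target modulo $\la$. We say that $(y,w)$ is \emph{$j$-visible} if there are distant active slots $a,b$ such that $\sigma_a$ fixes $y_a$ and $w'_a$, $\sigma_b$ fixes $y_b$ and $w'_b$, and
\[
g\longmapsto\langle gy_a,w'_b\rangle+(-1)^j\langle y_b,gw'_a\rangle\tag{12}
\]
is not the zero function. This depends only on the parity of $j$. Replacing $g$ by $g^{-1}$ shows that the condition is symmetric in $a$ and $b$.

\begin{stm}{Proposition 3.2.1}
Let $0\leqslant j<m$ and let $(y,w)$ be $j$-visible. Let $\theta$ be an $O$-linear form in the entries of a matrix $A$ which is congruent to $A\mapsto wAy$ modulo $\la$. Let $\psi$ be an additive character of $O/\la^{j+1}$ which is non-trivial on $\la^j$. Let $\mathcal E$ be an event prescribing all the symbols if $j\geqslant1$, and the sure event if $j=0$. Then $\Ex\big[1_{\mathcal E}\,\psi(\theta(A(\eta)))\big]$ is negligible.
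\end{stm}
\begin{proof}
Take $a,b$ as in the definition, with $\mathrm{ht}(b)\geqslant\mathrm{ht}(a)+1$. Take $j$ of the slots in (B2) and call them $1,\dots,j$. Let $\mathcal E'$ be the part of the condition $\mathcal E$ which concerns the values of $\eta_1,\dots,\eta_j$ on $G_v$ for $v\in S\cup\{q_a,q_b\}$.

Fix the markings and the primes in all other slots, and apply (5) to $F=1_{\mathcal E'}\psi(\theta(A(\eta)))$ in the $j+2$ remaining variables. The other conditions in $\mathcal E$ can be absorbed into the functions $u_i$. Indeed, each of them involves at most two variables, and there are none unless $j+2\geqslant3$. By convexity it is enough to show that
\[
\Ex\big[1_{\text{all vertices satisfy }\mathcal E'}\ \psi(\partial\theta)\big]\tag{13}
\]
is negligible. Here we have chosen two primes in each of the $j+2$ slots, namely $q_i,q_i'\in\mathcal P_i$, $r,r'\in\mathcal P_a$ and $s,s'\in\mathcal P_b$, and $\partial\theta$ is the alternating sum of $\theta(A(\eta))$ over the $2^{j+2}$ vertices. With negligible error we may assume that these primes are distinct.

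Let $\chi_i$ be the quotient of the characters attached to $q_i$ and $q_i'$. If all vertices satisfy $\mathcal E'$, then $\chi_i$ is trivial on $G_v$ for $v\in S\cup\{r,r',s,s'\}$.

Consider one entry of $A(\eta)$. The silent slots index no rows or columns. So, unless the entry lies in one of the blocks $(a,b)$ and $(b,a)$, at least $j+1$ of our slots index neither its row nor its column. Varying these slots evaluates a single element of $\Lambda$ at different characters. By (10) the entry then contributes $0$ to $\partial\theta$ modulo $\la^{j+1}$.

To the two remaining blocks we apply (10) with $\chi_1,\dots,\chi_j$, followed by Proposition 2.4.1 i) with $(y_1,w_1,y_2,w_2)=(y_a,w'_a,y_b,w'_b)$. The result is
\[
\partial\theta\equiv\la^j\big(\Phi(\Fr_s)-\Phi(\Fr_{s'})\big)\pmod{\la^{j+1}}.
\]

Now condition only on the primes $q_i,q_i',r,r'$ and their markings. This fixes $\Phi$. Let $K''$ be the compositum of $K$ and the fields of the $2j$ characters attached to the $q_i,q_i'$. Let $K'/K''$ be the extension cut out by $c$ and $c^*$. The field $K'$ is of the type considered in 1.2, and $\log\log|\mathrm{disc}\,K'|\leqslant\mathrm{ht}(a)Y+O(1)$.

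The conditions in $\mathcal E'$ which involve $s$ depend only on the image of $\Fr_s$ in $\Gal(K''/\Q)$. On the other hand, $\Phi(g_1g)=\Phi(g_1)+\Phi(g)$ for $g_1\in G_{K''}$. The group $G_{K''}$ contains the conjugates of $\tau_r$, so $\Phi$ is non-zero on it by Proposition 2.4.1 ii). Therefore $\psi(\la^j\Phi)$ has mean zero on each coset of $G_{K''}$. By (11), applied to the slot $b$, the expectation (13) is negligible.
\end{proof}

\hd{3.3. Ramification of residual classes.}
We call $y$ \emph{full} if its components at the active slots generate $\bT$ as a $G_\Q$-module. We call $w$ \emph{spread} if, for any $d$ active slots, there is an active slot $b$ distant from all of them with $w'_b\ne0$.

\begin{stm}{Lemma 3.3.1}
The following hold with probability $1-o(1)$.

i) Let $B$ be a residual module. If $c\in H^1(\Q,B)$ is unramified outside $S$ and the inactive primes, and is trivial at the prime of every test slot, then $c=0$.

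ii) Every $w\in\Sel_1^*$ with $c_w\ne0$ is spread.
\end{stm}
\begin{proof}
i) Fix the inactive primes. There are $\exp(O(Y))$ classes $c$ with the given ramification. If $c\neq0$, then by (6) it cuts out a non-trivial extension $K'/K$, and $\log\log|\mathrm{disc}\,K'|\leqslant4Y$. By (11), $c$ is trivial at a given test slot with probability at most $1/2$, and different slots are independent. So i) fails with probability at most $\exp(O(Y))\,2^{-c_1Y^2}$.

ii) Assume i), and let $w\in\Sel_1^*$ be a form which is not spread and has $c_w\neq0$. By i) and Lemma 2.3.1, there is an active slot $a$ with $w'_a\ne0$. There are also $d$ active slots such that $w'_b=0$ for every active slot $b$ distant from all of them.

Let $J$ be the set of test slots whose heights differ by at least $2$ from the heights of these $d$ slots. Then $|J|\geqslant c_1Y^2/2$ by (B1) and (B3). Every $b\in J$ is distant from $a$ and satisfies $w_b=0$. Let $w^0$ be obtained from $w$ by replacing all $w''_r$ by $0$. Then
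\[
w^0A(\eta)y\equiv0\pmod\la\qquad\text{for all $y$ supported on }J.\tag{14}
\]
By (B1), there are $\exp(O(Y))$ possibilities for the $d$ slots and for $w^0$.

Fix one possibility. The probability of (14) is the average, over $y$ supported on $J$, of $\Ex\,\psi(w^0A(\eta)y)$, where $\psi$ is a non-trivial character of $\F_p$. The pair $(y,w^0)$ is $0$-visible unless $\langle y_b,w'_a\rangle=0$ for all $b\in J$. By Proposition 3.2.1 this probability is at most $p^{-|J|}$ plus a negligible term. Summing over the possibilities gives $o(1)$.
\end{proof}

\hd{3.4. The descent.}
Let $\mathcal G$ be the event that at most $C_0$ elements of $\Sel_1^*$ are not spread. By Lemma 2.3.1 ii) it is implied by the conclusion of Lemma 3.3.1.

\begin{stm}{Proposition 3.4.1}
The probability that $\mathcal G$ holds, $\Sel_m$ contains a full vector and $\Sel^*_m$ contains a spread form is at most $C_2p^{-m/2}+o(1)$, where $C_2$ does not depend on $m$.
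\end{stm}
\begin{proof}
For $1\leqslant j<m$, partition the probability space according to the symbols and to $A(\eta)\bmod\la^j$. We call the parts \emph{$j$-cells}. There are $\exp(O(Y^4))$ of them. On a $j$-cell $\mathfrak a$, the spaces $\Sel_i$ and $\Sel_i^*$ for $i\leqslant j$ are constant, and so is $1_{\mathcal G}$. Put $\mathbf e(u)=\exp(2\pi iu/p)$. We claim that
\[
\Ex\big[1_{\mathfrak a}\,\mathbf e(\langle y,w\rangle_j)\big]\ \text{ is negligible if }(y,w)\in\Sel_j\times\Sel_j^*\text{ is $j$-visible.}\tag{15}
\]
Indeed, the same lifts $\tilde y,\tilde w$ can be used on the whole cell. Choose $\psi$ with $\psi(\la^ju)=\mathbf e(u)$, and expand the indicator of the condition on $A(\eta)\bmod\la^j$ in additive characters. These have the form $\psi(\la\theta'(A))$ with $\theta'$ linear. So (15) follows from Proposition 3.2.1, applied to the forms $\theta(A)=\tilde wA\tilde y+\la\theta'(A)$. The errors remain negligible when summed over all cells and all pairs.

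\smallskip
\emph{The first step.} Assume that $\mathcal G$ holds and let $y\in\Sel_1$ be full. Choose $d$ active slots at which its components generate $\bT$. If $w$ is spread, then there are one of these slots $a$ and a distant active slot $b$ such that
\[
g\mapsto\langle gy_a,w'_b\rangle\quad\text{is not the zero function.}\tag{16}
\]
If in addition $w'$ vanishes at the $d$ chosen slots, then $(y,w)$ is $1$-visible. Now the $w\in\Sel_1^*$ for which $(y,w)$ is not $1$-visible form a subspace. It follows that this subspace has at most $p^{d^2}C_0$ elements.

The number of full vectors in $\Sel_2$ is at most
\[
\sum_{y\in\Sel_1\ \rm full}\ \frac1{|\Sel_1^*|}\sum_{w\in\Sel^*_1}\mathbf e(\langle y,w\rangle_1).
\]
By (9) and (15), the expectation of this number multiplied by $1_{\mathcal G}$ is at most $p^{h+d^2}C_0+o(1)$.

\smallskip
\emph{The following steps.} For $i\in\{0,1\}$ and $2\leqslant j\leqslant m$, let $\mathcal N^i_j$ be $1_{\mathcal G}$ times the number of full $y\in\Sel_j$ such that $(y,w)$ is $i$-visible for some $w\in\Sel^*_j$. Then $\mathcal N^i_{j+1}\leqslant\mathcal N^i_j$.

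Suppose that $j<m$ and $j\equiv i\pmod 2$. On each $j$-cell, choose such a $w$ for each $y$ counted by $\mathcal N_j^i$. This $y$ can belong to $\Sel_{j+1}$ only if $\langle y,w\rangle_j=0$. Applying (15) to the non-zero multiples of $w$, we obtain
\[
\Ex\,\mathcal N^i_{j+1}\leqslant p^{-1}\,\Ex\,\mathcal N^i_j+o(1).
\]
Hence $\Ex\,\mathcal N^i_m\leqslant p^{h+d^2}C_0\,p^{-\lfloor(m-2)/2\rfloor}+o(1)$ for $i=0,1$.

Finally, let $y\in\Sel_m$ be full and $w\in\Sel_m^*$ spread. Since $p$ is odd, (16) shows that (12) is non-zero for at least one choice of sign. So $\mathcal N^0_m+\mathcal N^1_m\geqslant1$ on the event in the statement, and the Proposition follows.
\end{proof}

\hd{3.5. End of the proof.}
Let $\mathcal U$ be the set of subspaces of the same dimension as $W$ which give the same local condition $\cZ_p/\la^m$ as $W$, for every $T\in\mathcal T$. It is a neighbourhood of $W$. If $\eta(p)=1$ and $W(\eta)\in\mathcal U$, then replacing $W$ by $W(\eta)$ does not change the spaces $\Sel_j$ and $\Sel_j^*$.

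Take such an $\eta$ in a typical box, and suppose that the conclusions of Lemma 3.3.1 hold for all $T\in\mathcal T$. Since $W(\eta)\neq0$, there is a non-zero $c\in H^1_{f,\{p\}}(\Q,V\otimes\eta)$. Since $W(\eta)$ is a proper subspace, Poitou--Tate duality gives a non-zero $c^*\in H^1_{f,\{p\}}(\Q,(V\otimes\eta)^*(1))$ whose localisation at $p$ is orthogonal to $W(\eta)$.

The values of the cocycle $c$ span a stable lattice $T$. After scaling $c$ we may assume that $T\in\mathcal T$. Scale $c^*$ so that it has values in $(T\otimes\eta)^*(1)$ and is non-zero modulo $\la$. By Lemmas 2.3.1 iii) and 3.3.1 ii), $\Sel^*_m$ contains a spread form.

The vector $y=\mathbf y(c)\bmod\la$ lies in $\Sel_m$. Let $B$ be the quotient of $\bT$ by the submodule generated by the components of $y$ at the active slots. The image of $c$ in $H^1(\Q,B)$ is unramified at the active slots and at the silent primes. By (8) it is trivial at the test slots. So it vanishes by Lemma 3.3.1 i). The cocycle itself is then zero, because it vanishes at $\sigma_0$. But its values span $B$. Thus $B=0$ and $y$ is full.

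By Proposition 3.4.1, in each typical box the probability that $\eta(p)=1$ and $W(\eta)\in\mathcal U$ is at most $C_3p^{-m/2}+o(1)$, with $C_3$ independent of $m$. Summing over the boxes and averaging over the markings, we find that the number of such $\eta$ in $\cY(X)$ is at most $(C_3p^{-m/2}+o(1))\,\#\cY(2X)$. Since $\#\cY(2X)\ll\#\cY(X)$, it remains to take $m$ large. \qed

\section*{\S4. Trivial zeros of modular forms}

\hd{4.1. The $\ell$-invariant.}
Let $(f,p)$ be exceptional and let $W_f$ be the Galois representation of $f$, with coefficients in a finite extension $L$ of $E$. Put $U=W_f(k_0)^*(1)$. We recall the following from \cite[\S\S2.1 and 4.2]{Ben2}.

The space $H^1(\Q_p,U)$ has dimension two. The root $\alpha$ determines a rank one quotient of the $(\varphi,\Gamma)$-module of $U$. The induced map on $H^1$ is a surjection between planes, hence an isomorphism. Its target has a canonical basis, which gives a basis $\mathbf x_0,\mathbf y_0$ of $H^1(\Q_p,U)$. Up to a common scalar, this basis depends only on $U|_{G_p}$. By Kato's theorem \cite[Theorem 14.2]{Ka} and Poitou--Tate duality, the image of $H^1_{f,\{p\}}(\Q,U)$ in $H^1(\Q_p,U)$ is a line different from $L\mathbf x_0$. By definition it is spanned by $\mathbf y_0+\ell_\alpha(f)\mathbf x_0$.

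We identify Dirichlet characters with Galois characters in such a way that $f\otimes\eta$ corresponds to $U\otimes\eta$. For $\eta\in\cY$ with $\eta(p)=1$ we then have
\[
\mathrm{Im}\big(H^1_{f,\{p\}}(\Q,U\otimes\eta)\to H^1(\Q_p,U)\big)=L\,\big(\mathbf y_0+\ell_\alpha(f\otimes\eta)\,\mathbf x_0\big).\tag{17}
\]

The representation $U$ is irreducible over $L$ \cite{Ri}. The isotypic components of its socle as an $E[G_\Q]$-module are $L$-stable. Hence $U\simeq V^{\oplus e}$ over $E$, for some $e$ and some irreducible $E$-linear representation $V$.

\hd{4.2. The residual conditions.}

\begin{stm}{Lemma 4.2.1}
If $f$ satisfies {\bf (H)}, then $V$ satisfies conditions {\bf 1)} and {\bf 2)} of Section 2.1.
\end{stm}
\begin{proof}
We regard $\cH$ as a subgroup of $\mathrm{GL}_2(O_L)$ acting on $U$, and write $\overline U$ for the residual representation. Replace the element $\sigma$ of {\bf (H)} by its prime-to-$p$ part, so that it fixes $\mu_{p^\infty}$. Its eigenvalues on any module $B$ as in {\bf 2)} are conjugates of $\xi_1^{\pm1},\xi_2^{\pm1}$. Its eigenvalues on the $\F_p$-vector space $\mathrm{End}(\overline U)$ are conjugates of $1,(\xi_1/\xi_2)^{\pm1}$. By {\bf (H)} these two sets are disjoint. In particular {\bf 1)} holds.

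If $-1\in\cH$, then {\bf 2)} holds because this central element acts on $B$ by $-1$. Otherwise $-1$ is not in the residual image of $\cH$ either. By Dickson's classification, that image is then reducible or of order prime to $p$. So $\cH$ has a normal pro-$p$ subgroup $\cH_1$ of index prime to $p$, and $H^1(\cH,B)=\Hom_{\cH}(\cH_1,B)$. The graded pieces of the congruence filtration of $\cH_1$ embed $\sigma$-equivariantly in $\mathrm{End}(\overline U)$. Comparing eigenvalues gives $\Hom_\cH(\cH_1,B)=0$.
\end{proof}

\begin{stm}{Lemma 4.2.2}
An exceptional pair satisfies {\bf (H)} if $\overline\rho_f(G_{\Q(\mu_p)})$ contains a scalar other than $1$, or if $p\nmid N$ and $p+1\nmid3(k-1)$.
\end{stm}
\begin{proof}
The first case is clear. In the second case, $W_f|_{G_p}$ is crystalline and both Frobenius eigenvalues have valuation $(k-1)/2$. So it is irreducible, and
\[
v_p(a_p)\geqslant\frac{k-1}2>\Big\lfloor\frac{k-2}{p-1}\Big\rfloor .
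\]
In this range Berger, Li and Zhu \cite{BLZ} proved that the semisimplified reduction is the same as for $a_p=0$. Thus, up to duality, inertia acts on it by $\omega_2^{k-1}\oplus\omega_2^{p(k-1)}$, where $\omega_2$ is a fundamental character of level two.

Take an inertia element $\sigma$ such that $\omega_2(\sigma)$ has order $p+1$. It fixes $\mu_p$, and $\xi_2=\xi_1^p=\xi_1^{-1}$. Condition {\bf (H)} for this element says that $\xi_1^3\ne1$, that is, $p+1\nmid3(k-1)$.
\end{proof}

\hd{4.3. The main results.}
\hd{4.3.1. Proof of Theorem A.}
By Lemma 4.2.1 we may apply Theorem 2.1.1 to $V$. The line (17) equals $W(\eta)^{\oplus e}$, and $W\mapsto W^{\oplus e}$ is a closed embedding of Grassmannians over $E$.

Let $\mathcal L$ be an $L$-line in $H^1(\Q_p,U)$. If $\mathcal L$ is not of the form $W^{\oplus e}$, then some neighbourhood of $\mathcal L$ contains none of the lines (17). If $\mathcal L=W^{\oplus e}$, then $W$ is non-zero and proper, and Theorem 2.1.1 applies to it. Hence, given $\kappa'>0$, every point of $\mathbb P^1(L)$ has a neighbourhood which contains $\ell_\alpha(f\otimes\eta)$ only for a set of $\eta$ of upper density less than $\kappa'$ in $\cY$.

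Since $\mathbb P^1(L)$ is compact, every sufficiently small ball lies in one of these neighbourhoods. For large $C$, the sets $\{\ell\in L:v_p(\ell-\ell_0)>C\}$ and $\{\ell\in L:v_p(\ell)<-C\}$ are each contained in such a ball. By 1.3, the characters of order $p^n$ with $\eta(p)=1$ have positive lower density in $\cY$. Taking $\kappa'$ small enough, we obtain the second assertion of the theorem.

Taking $\ell_0=0$ and letting $\kappa\to0$ shows that $\ell_\alpha(f\otimes\eta)\neq0$ for $100\%$ of these characters. For them the zero is simple by (1). \qed

\hd{4.3.2. Proof of Theorem B.}
Now $k=3$, $\alpha=p$ and $p\nmid N$. We recall the construction of \cite[Chapter I]{MTT}. For $r\in\Q$ and a polynomial $P$ of degree at most $1$, consider the modular symbol $2\pi i\int_\infty^rf(z)P(z)\,dz$. Let $\phi(P,r)$ be its component of the sign relevant to $s=2$, divided by the period, so that $\phi(z,0)=\widetilde L(f,2)$. By assumption, $\phi(P,r)$ is integral for $P\in\Z[z]$. The form
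\[
\phi_{a,M}(P)=\phi\big(P(Mz+a),-a/M\big)
\]
depends only on $a$ modulo $M$. There is a unique distribution $\mu$ of order $1$ on $\Z_p^*$ such that, for $\deg P\leqslant1$,
\[
\int_{a+p^j\Z_p}P(x)\,\mu(x)=p^{-j}\big(\phi_{a,p^j}(P)-\ep(p)\,\phi_{a,p^{j-1}}(P)\big),\tag{18}
\]
and $L_p(f,s)=\int_{\Z_p^*}\omega(x)\langle x\rangle^{s-1}\mu(x)$. Thus $L'_p(f,2)=\int_{\Z_p^*}g(x)\,\mu(x)$ with $g(x)=x\log_px$.

Put $m_i(a,j)=\int_{a+p^j\Z_p}(x-a)^i\mu(x)$. By (18),
\[
v_p(m_0(a,j))\geqslant-j,\qquad v_p(m_1(a,j))\geqslant-1.
\]
The integral of $g$ is the limit of the sums
\[
I_j=\sum_{0<a<p^j,\ p\nmid a}\big(g(a)\,m_0(a,j)+g'(a)\,m_1(a,j)\big).
\]
The difference $I_{j+1}-I_j$ is a sum, over pairs with $b\equiv a\pmod{p^j}$, of the terms
\[
\big(g(b)-g(a)-g'(a)(b-a)\big)\,m_0(b,j+1)+\big(g'(b)-g'(a)\big)\,m_1(b,j+1).
\]
Write $b=a(1+u)$. The two coefficients are $a\sum_{i\geqslant2}(-u)^i/(i(i-1))$ and $\log_p(1+u)$. Since $p$ is odd, they are divisible by $p^{2j}$ and $p^j$ respectively. Hence $v_p(I_{j+1}-I_j)\geqslant j-1\geqslant0$, and $L'_p(f,2)\equiv I_1\pmod{\overline\Z_p}$.

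Next, $g(a)\equiv0$ and $g'(a)\equiv1\pmod p$. So (18) gives, modulo $\overline\Z_p$,
\[
L_p'(f,2)\equiv\sum_{a=1}^{p-1}m_1(a,1)\equiv-\frac{\ep(p)}p\sum_{a=1}^{p-1}\big(\phi(z,0)-a\,\phi(1,0)\big)\equiv\frac{\ep(p)}p\,\widetilde L(f,2).
\]
Comparing this with (1) and multiplying by $p$, we obtain
\[
(\ell_\alpha(f)+1)\,(p-\ep(p))\,\widetilde L(f,2)\equiv0\pmod{p\overline\Z_p}.
\]
As $p-\ep(p)$ is a unit, this is the inequality of Theorem B. Finally, $\widetilde L(f,2)$ is a non-zero algebraic integer which does not depend on $p$. So $\ell_\alpha(f)\equiv-1\pmod p$ for all but finitely many exceptional $p$, whatever the embedding $\overline\Q\subset\overline\Q_p$. \qed

\hd{4.4. Consequences.}
\hd{Corollaries 4.4.1.}
1) \emph{Let $(f,p)$ be any exceptional pair. For large $X$, there are $\gg X$ characters $\eta$ of order $2p$ and conductor at most $X$ such that $\eta(p)=1$ and $L_p(f\otimes\eta,s)$ has a simple zero at $s=k_0$.}

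Indeed, let $\nu$ be a quadratic character with $\nu(p)=1$ which ramifies at a prime not dividing $N$. Some inertia element at that prime acts on $W_{f\otimes\nu}$ by $-1$ and fixes $\mu_p$. So $f\otimes\nu$ satisfies {\bf (H)}, and we apply Theorem A to it with $n=1$.

\smallskip
2) For an abelian field $F$ in which $p$ splits completely, put $L_p(f/F,s)=\prod_\eta L_p(f\otimes\eta,s)$, the product being over the characters of $\Gal(F/\Q)$. \emph{If $(f,p)$ is exceptional and satisfies {\bf (H)}, then}
\[
\mathrm{ord}_{s=k_0}L_p(f/F,s)=\mathrm{ord}_{s=k_0}L_p(f,s)+p-1
\]
\emph{for $100\%$ of the cyclic fields $F$ of degree $p$ in which $p$ splits.} This follows from Theorem A, since each such field has $p-1$ non-trivial characters, all of the same conductor.

\smallskip
3) Let $f=q\prod_{i\geqslant1}(1-q^{4i})^6$, a CM newform of weight $3$ and level $16$. For $p\equiv3\pmod4$ its Hecke polynomial is $X^2-p^2$, so $(f,p)$ is exceptional. By Theorem B, the trivial zero is simple for all but finitely many of these primes. For those primes, 2) shows that $L_p(f/F,s)$ vanishes at $s=2$ to order exactly $p$, for $100\%$ of the fields $F$ above.

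\end{document}
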